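\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\coeff}{\operatorname{coeff}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Pic}{\operatorname{Pic}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\title[Log CY boundaries from log canonical polytopes]
{Log Calabi--Yau boundaries for int-amplified endomorphisms
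from log canonical polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of Yoshikawa's theorem on log Calabi--Yau
boundaries for int-amplified endomorphisms, based on Kawamata--Viehweg
vanishing and convexity. The proof needs no $\Q$-Gorenstein hypothesis,
so it also settles the conjecture of Broustet and Gongyo in general.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a surjective endomorphism $h$ of a normal complex projective
variety $X$. One calls $h$ \emph{int-amplified} when some ample Cartier
divisor $H$ has the property that $h^*H-H$ is ample, and
\emph{polarized} when one can even arrange $h^*H\sim qH$ with an integer
$q>1$. The variety $X$ is of \emph{Calabi--Yau type} when it underlies a
log canonical (lc) pair $(X,\Theta)$ with rational coefficients and
$K_X+\Theta\sim_\Q0$.

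The two notions are linked by a conjecture of Broustet and Gongyo.

\begin{conjecture}[{\cite[Conjecture 1.2]{BG17}}]\label{conj:BG}
If a normal complex projective variety has a polarized endomorphism,
then it is of Calabi--Yau type.
\end{conjecture}

Surfaces and Mori dream spaces were treated in \cite{BG17}, smooth
rationally connected varieties in \cite{Yos21}, smooth threefolds in
\cite{Men23}, and Gorenstein terminal threefolds in \cite{CZ25}.
Recently Yoshikawa \cite[Theorem 1.2 and Corollary 1.3]{Yos26} proved the
conjecture in every dimension, and for int-amplified endomorphisms,
provided that $X$ is $\Q$-Gorenstein or of klt type. That proof studies
the non-klt locus of a current attached to $h$, finds divisorial
eigenvaluations by volume minimization, and extracts them equivariantly.
It concludes by inversion of adjunction, induction on dimension, and
abundance. A related strategy for $\mathbf P^2$ appears in \cite{LM26}.

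We prove the following statement by a more elementary method. Here $R_h$
is the ramification divisor of $h$.

\begin{theorem}\label{thm:main}
Suppose that $h$ is an int-amplified endomorphism of a normal complex
projective variety $X$, and that an effective $\Q$-Weil divisor $B$
satisfies
\[
 R:=R_h+B-h^*B\geq0.
\]
Then $(X,\Theta)$ is lc and $K_X+\Theta\sim_\Q0$ for some $\Q$-Weil
divisor $\Theta\geq B$.
\end{theorem}

With the additional hypothesis that $K_X+B$ is $\Q$-Cartier, this is
\cite[Theorem 1.2]{Yos26}. Since we do not need that hypothesis, the case
$B=0$ gives the whole conjecture.

\begin{corollary}\label{cor:BG}
A normal complex projective variety with an int-amplified endomorphism is
of Calabi--Yau type. In particular, Conjecture~\ref{conj:BG} holds.
\end{corollary}

Let us describe the argument. Write $P:=(\deg h)^{-1}h_*$. From
\cite{Yos26} we take the starting point: the infinite sum
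\[
 B+PR+P^2R+\cdots
\]
behaves like a log Calabi--Yau boundary. In
Proposition~\ref{prop:series} we make this precise on one fixed
resolution of $X$. The difficulty is to replace the infinite sum by a
finite one in the same class without losing log canonicity. We show that
this step has nothing to do with dynamics.

\begin{theorem}\label{thm:finite}
Let $Y$ be a smooth complex projective variety of positive dimension,
with degrees taken against a fixed ample divisor. Let $\Gamma$ be an
$\R$-divisor and let $D_1,D_2,\ldots$ be effective $\R$-divisors on $Y$.
Assume that $\sum_j\deg D_j<\infty$ and that
$(Y,\Gamma+D_1+\cdots+D_N)$ is sub-lc for every $N$.

Then, for every absolutely convergent series $\sum_jw_j$ in a
finite-dimensional real vector space, there are real numbers $c_j\geq0$,
only finitely many of them nonzero, such that
\[
 \Bigl(Y,\Gamma+\sum_jc_jD_j\Bigr)\text{ is sub-lc}
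 \qquad\text{and}\qquad
 \sum_jc_jw_j=\sum_jw_j.
\]
\end{theorem}

To prove it, consider the coefficient vectors $x\in\R_{\geq0}^N$ for
which $(Y,\Gamma+\sum x_jD_j)$ is sub-lc, subject to one linear
inequality that bounds the degree. They form a polytope.
Proposition~\ref{prop:vertex} says that the number of nonzero coordinates
of a vertex is bounded independently of $N$. Carath\'eodory's theorem
then replaces each partial sum by a sum with boundedly many terms, and a
limit of such sums is again finite.

The bound comes from perturbing a vertex in $2^N$ ways, indexed by the
cube $\{0,1\}^N$. Each perturbation determines a space of sections of
bounded dimension. By vanishing and Riemann--Roch, this dimension is a
polynomial of degree at most $\dim Y$ on the cube. On a face of bounded
codimension it has a strict maximum at one corner, and this forces $N$ to
be bounded.

Several ingredients have earlier sources. Lemma~\ref{lem:norm} is a form
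of the norm computation in \cite[Section 3]{Yos26}. For numerical
classes, without control of singularities, the passage from the series to
a finite sum is in \cite[Proposition 3.2]{Men20}. The use of the Albanese
variety to pass from numerical to linear equivalence follows
\cite{MZ22} and \cite[Section 7]{Yos26}. Polytopes of log canonical
coefficients, for a fixed number of divisors, are studied in
\cite{LM11,HLQ21}. Making $h^0$ a polynomial by a vanishing theorem is
familiar from \cite{Sho85}, and Lemma~\ref{lem:cube} is due to Alon and
F\"uredi \cite{AF93}.

No result of \cite{Yos26} is assumed, and neither the minimal model
program nor abundance is used. The only dynamical result that we quote is
that the induced map on the Albanese variety is int-amplified. In
particular, the log canonicity of $(X,B)$ when $K_X+B$ is $\Q$-Cartier
\cite{BH14,CZ25} is a consequence of our proof rather than an input.
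On the other hand, we do not recover the explicit coefficients found in
\cite{Yos26}, or the theorem proved there on normalized ramification
divisors of iterates.

\section{Notation and standard results}\label{sec:notation}

\begin{itemize}
\item
All varieties are irreducible, normal, and projective over $\C$.
Theorem~\ref{thm:main} is trivial for a point, so they have positive
dimension. Divisors are finite combinations of prime Weil divisors. For
an integral divisor $L$ on $Z$, we view $H^0(Z,L)$ as a subspace of the
function field.

\item
The class of an $\R$-divisor $D$ in $\Cl(X)_\R:=\Cl(X)\otimes\R$ is
written $\cl(D)$. If $\cl(D)=0$, then $D$ is a real combination of
principal divisors, hence $\R$-Cartier and numerically trivial. For a
$\Q$-divisor, $\cl(D)=0$ means $D\sim_\Q0$.

\item
On a smooth variety $Y$ of dimension $n$, we write $[D]\in N^1(Y)_\R$ for
the numerical class. We fix a norm on this space and an ample divisor
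$H_Y$, and put $\deg D:=D\cdot H_Y^{n-1}$.

\item
Let $\Delta$ be an $\R$-divisor with $K_X+\Delta$ $\R$-Cartier. For a
birational morphism $\mu\colon Z\to X$, the \emph{crepant pullback}
$\Delta_Z$ is defined by $K_Z+\Delta_Z=\mu^*(K_X+\Delta)$, where
$\mu_*K_Z=K_X$. We call $(X,\Delta)$ \emph{sub-lc} if all crepant
pullbacks have coefficients at most one, and \emph{lc} if moreover
$\Delta\geq0$. It suffices to test one log resolution
\cite[Section 2.3]{KM98}. For $Y$ smooth, $(Y,\Delta)$ is sub-lc exactly
when
\begin{equation}\label{eq:sublc}
 \ord_E\Delta\leq A_Y(E)
 \quad\text{for every prime divisor $E$ over $Y$},
\end{equation}
where $A_Y(E)$ is the log discrepancy with respect to $(Y,0)$.
\end{itemize}

Besides resolution of singularities and basic facts on abelian varieties
and polytopes, we use the following results.

\begin{enumerate}
\item[(F1)]
\emph{Kawamata--Viehweg vanishing} \cite[Theorem 9.1.18]{Laz04}.
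If $Z$ is smooth and $D$ is a nef and big $\Q$-divisor whose fractional
part has simple normal crossing support, then
$H^i(Z,K_Z+\lceil D\rceil)=0$ for $i>0$.

\item[(F2)]
\emph{Riemann--Roch.} For integral divisors $L,G_1,\ldots,G_r$ on a
smooth variety $Z$, the function $t\mapsto\chi(Z,L+\sum t_iG_i)$ on
$\Z^r$ is a polynomial of total degree at most $\dim Z$.

\item[(F3)]
On a smooth variety $Y$ there is a constant $C$ with
$\|[D]\|\leq C\deg D$ for all effective $\R$-divisors $D$. Indeed, for
fixed ample $A_1,\ldots,A_{n-1}$, the number $D\cdot A_1\cdots A_{n-1}$
lies between $0$ and a fixed multiple of $\deg D$, and such functionals
span the dual of $N^1(Y)_\R$.

\item[(F4)]
The exceptional prime divisors of a resolution $Y\to X$ are linearly
independent in $N^1(Y)_\R$, by the negativity lemma
\cite[Lemma 3.39]{KM98}.

\item[(F5)]
If $h\colon X\to X$ is int-amplified and $Y$ is a resolution of $X$, then
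the self-morphism induced by $h$ on the Albanese variety of $Y$ is
int-amplified \cite[Theorem 1.8(2)]{Men20}.
\end{enumerate}

\section{The ramification series on a resolution}\label{sec:series}

This section produces the data to which Theorem~\ref{thm:finite} will be
applied. We show that normalized pushforward preserves log canonicity and
contracts divisor classes, and then iterate it.

\begin{notation}\label{not:setup}
Let $X,B,h,R$ be as in Theorem~\ref{thm:main}. Fix an ample Cartier
divisor $H$ with $h^*H-H$ ample. Since $h^*H$ is ample, $h$ is finite.
Put $d:=\deg h$ and let $P:=d^{-1}h_*$ act on $\Q$-divisors. Fix a
resolution $\pi\colon Y\to X$ that is an isomorphism over the smooth
locus $X_{\mathrm{reg}}$. For a $\Q$-divisor $D$ on $X$, write
\[
 D^{(j)}:=\pi_*^{-1}(P^jD)
\]
for the strict transform of $P^jD$ on $Y$.
\end{notation}

\subsection{Normalized pushforward}

The operator $P$ preserves effectivity, and $Ph^*=\mathrm{id}$. The
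formula
\begin{equation}\label{eq:norm}
 h_*\operatorname{div}(f)=\operatorname{div}(\Nm f)
\end{equation}
shows that it preserves $\Q$-linear equivalence. As $h$ is finite, a
Cartier divisor is principal on $h^{-1}(U)$ for a suitable neighborhood
$U$ of any given point. Hence $P$ also preserves $\Q$-Cartier divisors.

\begin{lemma}\label{lem:norm}
Let $(X,\Delta)$ be sub-lc with rational coefficients, and put
$\Delta^+:=P(R_h+\Delta)$. Then $K_X+\Delta^+\sim_\Q P(K_X+\Delta)$, and
$(X,\Delta^+)$ is sub-lc.
\end{lemma}

\begin{proof}
Write $h\colon X'\to X$ to distinguish the source from the target, regard
$\Delta$ as a divisor on $X'$, and take $K_{X'}=h^*K_X+R_h$. Then
$K_X+\Delta^+=d^{-1}h_*(K_{X'}+\Delta)$, which gives the first assertion
and shows that $K_X+\Delta^+$ is $\Q$-Cartier.

Let $\mu\colon Z\to X$ be a birational morphism. Let $g\colon Z'\to Z$ be
the normalization of $Z$ in the function field of $X'$, and let
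$\mu'\colon Z'\to X'$ be the induced birational morphism. On $\Q$-Cartier
divisors we have $\mu^*h_*=g_*\mu'^*$, because both sides are computed by
the norm of a local equation, as in \eqref{eq:norm}. Together with
$K_{Z'}=g^*K_Z+R_g$, this gives
\[
 \Delta^+_Z=d^{-1}g_*(R_g+\Delta_{Z'}).
\]
Let $E$ be a prime divisor on $Z$, and let $E_i$ be the prime divisors
above it, with ramification indices $e_i$ and residue degrees $f_i$. Then
\[
 \coeff_E\Delta^+_Z
 =\frac1d\sum_if_i\bigl(e_i-1+\coeff_{E_i}\Delta_{Z'}\bigr)
 \leq\frac1d\sum_if_ie_i=1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:decay}
Let $D$ be a $\Q$-divisor on $X$. Then $\sum_j\|[D^{(j)}]\|<\infty$, and
$\ord_ED^{(j)}\to0$ for every prime divisor $E$ over $Y$. If $D$ is
effective and Cartier, then also $[\pi^*P^jD]\to0$.
\end{lemma}

\begin{proof}
By linearity we may assume $D\geq0$. Write $D'\preceq D''$ if $D''-D'$ is
$\Q$-linearly equivalent to an effective divisor; $P$ preserves this
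relation. Choose a rational number $0<\theta<1$ with $\theta h^*H-H$
ample, and an integer $a>0$ with $D\preceq aH$. Then $PH\preceq\theta H$,
so $P^jD\preceq a\theta^jH$. Thus there are $\Q$-divisors
$G_j\geq P^jD$ with $G_j\sim_\Q a\theta^jH$, and
\[
 0\leq D^{(j)}\leq\pi^*G_j.
\]
If $D$ is Cartier, then $0\leq\pi^*P^jD\leq\pi^*G_j$ as well. The
assertions on numerical classes now follow from (F3). Finally, if $E$
lies on a smooth model $\mu\colon Z\to Y$, then
\[
 0\leq\ord_E(D^{(j)})\deg E\leq\deg\mu^*\pi^*G_j=O(\theta^j).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:class}
For every $\Q$-divisor $D$ on $X$, the classes $\cl(P^jD)$, $j\geq0$,
span a finite-dimensional subspace of $\Cl(X)_\R$, and their series
converges absolutely in that subspace.
\end{lemma}

\begin{proof}
It suffices to show that $P$ is annihilated on $\Cl(X)_\Q$ by a nonzero
rational polynomial whose roots have modulus less than one. Indeed, the
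span is then finite-dimensional, and $P$ acts on it with spectral radius
less than one. Let $\Cl^0\subseteq\Cl(X)_\Q$ be the subspace spanned by
$\pi_*\Pic^0(Y)$. We treat $\Cl^0$ and the quotient separately.

Let $Y\to A$ be the Albanese morphism, and let
$\alpha\colon X_{\mathrm{reg}}\to A$ be its restriction. Under
$\Cl(X)=\Pic(X_{\mathrm{reg}})$, the space $\Cl^0$ is spanned by
$\alpha^*\Pic^0(A)$. The induced morphism $g\colon A\to A$ satisfies
$\alpha\circ h=g\circ\alpha$ on
$X_{\mathrm{reg}}\cap h^{-1}(X_{\mathrm{reg}})$, whose complement has
codimension at least two. Write $g$ as a homomorphism $g_0$ followed by a
translation. Then $h^*\alpha^*=\alpha^*g_0^*$ on $\Pic^0(A)$.

By (F5), the differential of $g_0$ strictly expands the positive definite
Hermitian form of some ample divisor, so its eigenvalues have modulus
greater than one. These eigenvalues and their conjugates are the roots of
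the characteristic polynomial $\psi\in\Z[t]$ of $g_0$ on $H_1(A,\Z)$. We
have $\psi(g_0)=0$, hence $\psi(g_0^*)=0$ on $\Pic^0(A)$ by duality.
Therefore $h^*$ preserves $\Cl^0$ and $\psi(h^*)=0$ there. In particular
$h^*$ is bijective on $\Cl^0$, with inverse $P$. So $P$ preserves $\Cl^0$
and is annihilated on it by $t^{\deg\psi}\psi(1/t)$.

The quotient $\Cl(X)_\Q/\Cl^0$ is finite-dimensional, since $\pi_*$ maps
$N^1(Y)_\Q$ onto it. For any $\Q$-divisor $D'$, the class of $P^jD'$ in
the quotient is the image of $[D'^{(j)}]$, and so tends to zero by
Lemma~\ref{lem:decay}. Thus the characteristic polynomial of $P$ on the
quotient has roots of modulus less than one. Its product with
$t^{\deg\psi}\psi(1/t)$ is the required polynomial.
\end{proof}

\subsection{The limiting boundary}

\begin{proposition}\label{prop:series}
There is an $\R$-divisor $\Gamma$ on $Y$ with $\pi_*\Gamma=B$ such that
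$(Y,\Gamma+R^{(1)}+\cdots+R^{(J)})$ is sub-lc for every $J$, and
\begin{equation}\label{eq:numerical}
 [K_Y+\Gamma]+\sum_{j\geq1}[R^{(j)}]=0.
\end{equation}
\end{proposition}

\begin{proof}
Fix $K_Y$ and put $K_X=\pi_*K_Y$. Choose an effective Cartier divisor $G$
on $X$ with $K_Y+\pi^*G\geq0$; a large multiple of a hypersurface section
containing the images of the components of $K_Y$ will do. Put
\[
 T:=-(K_X+B+G),\qquad
 \Delta_N:=B+\sum_{j=1}^NP^jR+P^NT\qquad(N\geq0).
\]
Then $K_X+\Delta_0=-G$, and the crepant pullback of $\Delta_0$ to $Y$ is
$-K_Y-\pi^*G\leq0$. Hence $(X,\Delta_0)$ is sub-lc. Since
$P(R_h+B)=B+PR$, we have $\Delta_{N+1}=P(R_h+\Delta_N)$. By
Lemma~\ref{lem:norm}, every $(X,\Delta_N)$ is sub-lc and
$K_X+\Delta_N\sim_\Q-P^NG$.

The crepant pullback of $\Delta_N$ to $Y$ has the form
\[
 \Delta_{N,Y}=\pi_*^{-1}B+\sum_{j=1}^NR^{(j)}+T^{(N)}+\Xi_N
\]
with $\Xi_N$ exceptional. By Lemma~\ref{lem:decay}, the classes
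$[K_Y+\Delta_{N,Y}]=-[\pi^*P^NG]$ and $[T^{(N)}]$ tend to zero, and
$\sum_j[R^{(j)}]$ converges. So $[\Xi_N]$ converges. By (F4), $\Xi_N$
converges coefficientwise to an exceptional $\R$-divisor $\Xi$. The
divisor $\Gamma:=\pi_*^{-1}B+\Xi$ satisfies \eqref{eq:numerical}.

Fix $J$ and a prime divisor $E$ over $Y$. For $N\geq J$, the effectivity
of $R$ gives
\[
 \ord_E\Bigl(\pi_*^{-1}B+\Xi_N+\sum_{j=1}^JR^{(j)}\Bigr)+\ord_ET^{(N)}
 \leq\ord_E\Delta_{N,Y}\leq A_Y(E).
\]
Let $N\to\infty$. Since $\ord_ET^{(N)}\to0$, we obtain \eqref{eq:sublc}
for $\Gamma+\sum_{j\leq J}R^{(j)}$.
\end{proof}

\section{Log canonical polytopes and finite sums}\label{sec:polytopes}

Here we prove Theorem~\ref{thm:finite}. The section is independent of the
previous one: $Y$ is any smooth variety, of dimension $n$, and $\Gamma$
is any $\R$-divisor on it.

\subsection{A bound for vertices}

\begin{lemma}[\cite{AF93}]\label{lem:cube}
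If $f\in\R[t_1,\ldots,t_r]$ vanishes at every point of $\{0,1\}^r$ except
the origin, and $f(0)\neq0$, then $\deg f\geq r$.
\end{lemma}

\begin{proof}
The functional $u\mapsto\sum_{t\in\{0,1\}^r}(-1)^{t_1+\cdots+t_r}u(t)$
kills every monomial that omits a variable, but takes the value
$f(0)\neq0$ on $f$.
\end{proof}

\begin{proposition}\label{prop:vertex}
For every $\delta>0$ there is an integer $k=k(Y,\Gamma,\delta)$ with the
following property. Let $D_1,\ldots,D_N$ be effective $\R$-divisors on
$Y$, and let $\delta_j\geq\deg D_j$ be positive real numbers. For
$x\in\R^N$ put $\Delta(x):=\Gamma+\sum_jx_jD_j$. Then
\[
 Q:=\Bigl\{x\in\R_{\geq0}^N\Bigm|
 \sum_j\delta_jx_j\leq\delta,\ (Y,\Delta(x))\text{ is sub-lc}\Bigr\}
\]
is a polytope, and each of its vertices has at most $k$ nonzero
coordinates.
\end{proposition}

\begin{proof}
By (F3), there is a very ample divisor $M$ such that $M-(K_Y+\Gamma+D)$
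is ample for every effective $\R$-divisor $D$ of degree at most $\delta$.
Choose an effective integral divisor $F$ such that $F+\Gamma$ has
positive coefficient along every component of $\Gamma$. We show that one
can take
\[
 k:=(n+1)m,\qquad\text{where }m:=h^0(Y,M+F).
\]

Let $\Sigma$ be the union of the supports of $\Gamma,D_1,\ldots,D_N$.
Take a log resolution $\mu\colon Z\to Y$ of $\Sigma$ that is an
isomorphism outside $\Sigma$. Below, $E$ runs through the components of
the simple normal crossing divisor $\mu^{-1}(\Sigma)$. Write
\[
 \mu^*(K_Y+\Delta(x))=K_Z+\sum_E\gamma_E(x)E.
\]
The functions $\gamma_E$ are affine, and $Q$ is the locus where the
finitely many affine functions
\begin{equation}\label{eq:list}
 -x_j,\qquad \sum_j\delta_jx_j-\delta,\qquad \gamma_E(x)-1
\end{equation}
are nonpositive. It is bounded, so it is a polytope.

Let $c$ be a vertex. It remains a vertex when we discard the $D_j$ with
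$c_j=0$. We may therefore assume from the outset that every $c_j$ is
positive, and we must prove $N\leq(n+1)m$.

\smallskip
\emph{Step 1: spaces of sections.}
Replace $M$ by a member of $|M|$ containing none of the sets $\mu(E)$.
For $x\in\R^N$ put
\[
 L(x):=\mu^*M+\sum_E\bigl(1-\lceil\gamma_E(x)\rceil\bigr)E,
 \qquad V(x):=H^0(Z,L(x)).
\]
These spaces have three properties:
\begin{enumerate}
\item[(a)] the constant function $1$ lies in $V(x)$ if and only if
$(Y,\Delta(x))$ is sub-lc;
\item[(b)] $\dim V(c)\leq m$;
\item[(c)] $\dim V(x)=\chi(Z,L(x))$ for all $x$ near $c$.
\end{enumerate}
For (a), no $E$ is a component of $\mu^*M$, so $L(x)\geq0$ exactly when
all $\gamma_E(x)\leq1$. For (b), the divisor $F+\Delta(c)$ has positive
coefficient along every component of $\Sigma$, so $\mu_*L(c)\leq M+F$.
For (c), the divisor $M-K_Y-\Delta(x)$ is ample when $x$ is near $c$.
Given such an $x$, choose an effective $\R$-divisor $S$ with support
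$\Sigma$ and sufficiently small coefficients such that
$A:=M-K_Y-\Delta(x)+S$ is an ample $\Q$-divisor. Each $\ord_ES$ is small
and positive, so
\[
 K_Z+\lceil\mu^*A\rceil
 =\mu^*M+\sum_E\lceil\ord_ES-\gamma_E(x)\rceil E=L(x).
\]
Now (c) follows from (F1).

\smallskip
\emph{Step 2: a cube of perturbations.}
The polytope $Q$ contains $\prod_j[0,c_j]$, so it has dimension $N$.
Choose a chain of faces
\[
 \{c\}=Q_0\subsetneq Q_1\subsetneq\cdots\subsetneq Q_N=Q
\]
and points $p_i\in Q_i\setminus Q_{i-1}$. Then $c,p_1,\ldots,p_N$
affinely span $\R^N$. For a sufficiently small $\varepsilon>0$, put
\[
 x_t:=c+\sum_{i=1}^N(-1)^{t_i}\varepsilon^i(p_i-c)
 \qquad\bigl(t\in\{0,1\}^N\bigr).
\]
Define the \emph{level} of a nonconstant affine function $\phi$ to be the
least $i$ with $\phi(p_i)\neq\phi(c)$. As $\varepsilon$ is small, every
function $\phi$ of level $i$ in the list \eqref{eq:list} satisfies
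\begin{equation}\label{eq:sign}
 \operatorname{sign}\bigl(\phi(x_t)-\phi(c)\bigr)
 =(-1)^{t_i}\operatorname{sign}\bigl(\phi(p_i)-\phi(c)\bigr).
\end{equation}
Thus this sign depends on a single coordinate of $t$.

The integer $\lceil\gamma_E(x_t)\rceil$ equals
$\lceil\gamma_E(c)\rceil+1$ if $\gamma_E(c)\in\Z$ and
$\gamma_E(x_t)>\gamma_E(c)$, and equals $\lceil\gamma_E(c)\rceil$
otherwise. For $s\in\{0,1\}$, let $G_{i,s}$ be the sum of those $E$ for
which $\gamma_E(c)\in\Z$, the level of $\gamma_E$ is $i$, and
$(-1)^s(\gamma_E(p_i)-\gamma_E(c))>0$. No two of the $G_{i,s}$ have a
common component. Putting $V_{i,s}:=H^0(Z,L(c)-G_{i,s})\subseteq V(c)$, we
obtain from \eqref{eq:sign} that
\begin{equation}\label{eq:cube}
 L(x_t)=L(c)-\sum_{i=1}^NG_{i,t_i},
 \qquad
 V(x_t)=\bigcap_{i=1}^NV_{i,t_i}.
\end{equation}
In particular $L(x_t)=L(x_0)+\sum_it_i(G_{i,0}-G_{i,1})$, where $x_0$
corresponds to $t=0$. By (c) and (F2), there is a polynomial $\Phi$ of
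degree at most $n$ such that
\[
 \dim V(x_t)=\Phi(t)\qquad\bigl(t\in\{0,1\}^N\bigr).
\]

\smallskip
\emph{Step 3: a strict maximum on a large face of the cube.}
The point $x_0$ is a convex combination of $c,p_1,\ldots,p_N$. So
$x_0\in Q$, and $1\in V(x_0)$ by (a).

A face of $Q$ is cut out in $Q$ by the vanishing of some of the functions
\eqref{eq:list}. Hence, for each $i$, one of these functions, say
$\phi_i$, vanishes on $Q_{i-1}$ and is negative at $p_i$. Its level is
$i$, so the $\phi_i$ are distinct. None of them is a function $-x_j$,
because $c_j>0$. Thus, with at most one exceptional index $i$, the
function $\phi_i$ has the form $\gamma_E-1$. For a nonexceptional $i$,
\eqref{eq:sign} and (a) give
\begin{equation}\label{eq:exit}
 t_i=1\quad\Longrightarrow\quad\phi_i(x_t)>0
 \quad\Longrightarrow\quad1\notin V(x_t).
\end{equation}

By (b), the nonzero subspace $V(x_0)=\bigcap_iV_{i,0}$ has codimension at
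most $m-1$ in $V(c)$. It is therefore already cut out in $V(c)$ by at
most $m-1$ of the $V_{i,0}$. Let $I$ consist of their indices together
with the exceptional index, if there is one. Then $|I|\leq m$. Suppose
that $t\neq0$ and that $t_i=0$ for all $i\in I$. Then
$V(x_t)\subseteq V(x_0)$ by \eqref{eq:cube}, and the inclusion is strict
by \eqref{eq:exit}. Hence, for all such $t$,
\[
 \Phi(t)\in\{0,1,\ldots,a-1\},\qquad\text{where }a:=\Phi(0)\leq m.
\]

Finally, set $t_i=0$ for $i\in I$ in the polynomial
$\prod_{b=0}^{a-1}(\Phi-b)$. The result has degree at most $nm$ and
satisfies the hypothesis of Lemma~\ref{lem:cube} in the remaining $N-|I|$
variables. Therefore $N\leq|I|+nm\leq(n+1)m$.
\end{proof}

\subsection{From infinite sums to finite sums}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $r$ be the dimension of the space containing the $w_j$. Choose
positive numbers $\delta_j\geq\deg D_j$ such that
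\[
 \delta:=\sum_j\delta_j<\infty
 \qquad\text{and}\qquad
 \|w_j\|/\delta_j\longrightarrow0.
\]
For instance, with $\tau_j:=\sum_{i\geq j}(\|w_i\|+2^{-i})$, one can take
$\delta_j:=\deg D_j+\sqrt{\tau_j}-\sqrt{\tau_{j+1}}$. Let
$k=k(Y,\Gamma,\delta)$ be given by Proposition~\ref{prop:vertex}, and let
$Q^N$ be the polytope attached there to $D_1,\ldots,D_N$ and
$\delta_1,\ldots,\delta_N$.

By hypothesis $(1,\ldots,1)\in Q^N$. So $w_1+\cdots+w_N$ lies in the
convex hull of the images of the vertices of $Q^N$ under
$x\mapsto\sum x_jw_j$. By Carath\'eodory's theorem, it lies in the convex
hull of at most $r+1$ of these images. We thus find $c^N\in Q^N$, with at
most $(r+1)k$ nonzero coordinates, such that
\begin{equation}\label{eq:partial}
 \sum_jc^N_jw_j=w_1+\cdots+w_N.
\end{equation}
Put $c^N_j:=0$ for $j>N$. Since $0\leq c^N_j\leq\delta/\delta_j$, along a
subsequence each $c^N_j$ converges to some $c_j\geq0$. At most $(r+1)k$
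of the $c_j$ are nonzero, for otherwise the same bound would fail for
some $c^N$.

Let $J$ be so large that $c_j=0$ for $j>J$. For every prime divisor $E$
over $Y$ we have $\ord_E(\Gamma+\sum_{j\leq J}c^N_jD_j)\leq A_Y(E)$,
because the omitted terms are effective. Passing to the limit shows that
$(Y,\Gamma+\sum_jc_jD_j)$ is sub-lc. Moreover, \eqref{eq:partial} and
$\sum_j\delta_jc^N_j\leq\delta$ give
\[
 \Bigl\|\sum_{j\leq J}c^N_jw_j-\sum_{j\leq N}w_j\Bigr\|
 \leq\sum_{j>J}c^N_j\|w_j\|
 \leq\delta\sup_{j>J}\frac{\|w_j\|}{\delta_j}.
\]
Letting $N\to\infty$ along the subsequence, and then $J\to\infty$, we get
$\sum_jc_jw_j=\sum_jw_j$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We apply Theorem~\ref{thm:finite} to the ramification series, keeping
track of both its numerical class on $Y$ and its linear equivalence class
on $X$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
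Use Notation~\ref{not:setup}, and take $\Gamma$ from
Proposition~\ref{prop:series}. The ramification formula gives
$R\sim_\Q(K_X+B)-h^*(K_X+B)$, hence
\[
 P^jR\sim_\Q P^j(K_X+B)-P^{j-1}(K_X+B)\qquad(j\geq1).
\]
By Lemma~\ref{lem:class} for $D=K_X+B$, the classes $\cl(P^jR)$ lie in a
finite-dimensional subspace $W\subseteq\Cl(X)_\R$, and their series
converges absolutely. It telescopes to
\begin{equation}\label{eq:linear}
 \sum_{j\geq1}\cl(P^jR)=-\cl(K_X+B).
\end{equation}
By Lemma~\ref{lem:decay} and Proposition~\ref{prop:series},
Theorem~\ref{thm:finite} applies to $\Gamma$ and
\[
 D_j:=R^{(j)},\qquad
 w_j:=\bigl([R^{(j)}],\cl(P^jR)\bigr)\in N^1(Y)_\R\oplus W.
\]
Let $c=(c_1,\ldots,c_N)$ contain all the nonzero coefficients that it
provides. Put
\[
 \Omega:=\Gamma+\sum_{j=1}^Nc_jR^{(j)},\qquad
 \Theta(x):=B+\sum_{j=1}^Nx_jP^jR\quad(x\in\R^N).
\]
Then $(Y,\Omega)$ is sub-lc and $\pi_*\Omega=\Theta(c)$. By
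\eqref{eq:numerical} and \eqref{eq:linear},
\[
 [K_Y+\Omega]=0,\qquad\cl(K_X+\Theta(c))=0.
\]
In particular $K_X+\Theta(c)$ is $\R$-Cartier. The divisor
$K_Y+\Omega-\pi^*(K_X+\Theta(c))$ is exceptional and numerically trivial,
so it vanishes by (F4). Thus $\Omega$ is the crepant pullback of
$\Theta(c)$, and $(X,\Theta(c))$ is lc.

It remains to make the coefficients rational. The equation
$\cl(K_X+\Theta(x))=0$ has coefficients in the $\Q$-vector space
$\Cl(X)_\Q$, so it defines a rational affine subspace
$\Lambda\subseteq\R^N$. Fix a log resolution of $X$ and the supports of
$B,PR,\ldots,P^NR$. On it, the coefficients of the crepant pullback of
$\Theta(x)$ are affine functions of $x\in\Lambda$ that take rational
values at rational points. Hence
\[
 \{x\in\Lambda\cap\R^N_{\geq0}\mid(X,\Theta(x))\text{ is lc}\}
\]
is a rational polyhedron. It contains $c$, so it contains a rational
point $x$. The $\Q$-divisor $\Theta:=\Theta(x)$ satisfies $\Theta\geq B$
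and $K_X+\Theta\sim_\Q0$, and $(X,\Theta)$ is lc.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BG}]
The divisor $R_h$ is effective, so Theorem~\ref{thm:main} applies with
$B=0$.
\end{proof}

\end{document}
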